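# Self-Similar Pinch-Off and Rupture: Complex Ends and Infinitely Many Profiles

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the surface diffusion flow in $\mathbb R^3$ has infinitely many self-similar pinch-off solutions, and that the thin-film equation with van der Waals forces has infinitely many self-similar rupture solutions. Both families were predicted numerically in the late 1990s. We replace the far-field condition of the profile equation by the exclusion of a growing mode at infinity. We do this at two different ends of the complex plane. Each end selects a unique initial condition, holomorphic in a small parameter, and the two selections are exponentially close. Landau's theorem on Laplace transforms then forces a real connection for infinitely many parameter values. No Stokes constant is evaluated and no computer is used. We also show that each pinch-off profile we construct models the singularity of a closed embedded surface.

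**Keywords:** surface diffusion, thin-film rupture, self-similar singularities, asymptotically autonomous systems, centre-stable manifold, selection beyond all orders.

## 1 Introduction

Let $M_t$ be a family of surfaces in $\mathbb R^3$ with outward normal velocity $\mathcal V$ and mean curvature $\kappa$ (the sum of the principal curvatures, positive on spheres). Consider the *surface diffusion flow*
$$\mathcal V=\Delta_{M_t}\kappa ,\tag{1.1}$$
and, for a liquid film of thickness $h(x,t)>0$, the *van der Waals thin-film equation*
$$h_t+\left(h^3h_{xxx}+h^{-1}h_x\right)_x=0 .\tag{1.2}$$
In simulations, necks pinch off under (1.1) and films rupture under (1.2) in a self-similar way. Computations show an apparently infinite sequence of similarity profiles in each problem [1, 17, 19]. The obstacle to a proof is that the selection of this sequence is invisible at every order of perturbation theory.

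Our view of the far-field condition draws on an idea of Wieczorek, Xie and Jones [16]. They attach the limit system at infinity to the phase space, and identify the solutions of interest with a *unique* centre-stable manifold of a saddle of that system. We prove an analogous uniqueness property in complex time, where it yields holomorphic dependence on parameters.

### 1.1 The Basic Setting

Rotate the graph of $\lambda R(x/\lambda)$, with $\lambda=(-4t)^{1/4}$, about the $x$-axis. The resulting surfaces solve (1.1) for $t<0$ if
$$\Bigg(\frac{R\,\kappa_y}{\sqrt{1+R_y^2}}\Bigg)_y+R\,(R-yR_y)=0,\qquad 
\kappa=\frac1{R\sqrt{1+R_y^2}}-\frac{R_{yy}}{(1+R_y^2)^{3/2}} .\tag{1.3}$$
Similarly, $h=\lambda H(x/\lambda^2)$ with $\lambda=(-5t/2)^{1/5}$ solves (1.2) if
$$\left(H^3H_{yyy}+H^{-1}H_y\right)_y=\tfrac12\,(H-2yH_y).\tag{1.4}$$

**Definition 1.1.** A *pinch-off profile* is a positive even solution of (1.3) on $\mathbb R$ for which $R(y)/|y|$ has a finite positive limit at infinity. A *rupture profile* is a positive even solution of (1.4) on $\mathbb R$ for which $H(y)/|y|^{1/2}$ has such a limit.

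For $n\in\{3,\tfrac32\}$, let the *limit profile* $\rho_0$ solve
$$(\log\rho_0)_{\xi\xi}=\rho_0^{\,n-2}\left(\rho_0-\xi\,\partial_\xi\rho_0\right),\qquad \rho_0(0)=1,\quad \partial_\xi\rho_0(0)=0 .\tag{1.5}$$

**Theorem 1.1** (Infinitely Many Profiles). *For each $n\in\{3,\frac32\}$ there are numbers $\varepsilon_k\downarrow0$ and $c_k>0$, and even analytic functions $\rho_k$, increasing for $\xi>0$, with*
$$\rho_k(0)=1,\qquad \sup_{\mathbb R}\left|\frac{\rho_k}{\rho_0}-1\right|\le C\varepsilon_k|\log\varepsilon_k|,\qquad \rho_k(\xi)=c_k|\xi|+O(|\xi|^{-n})\ \text{ as }|\xi|\to\infty,$$
*such that:*

- *for $n=3$, each $R_k(y)=\varepsilon_k^{1/2}\rho_k(\varepsilon_k^{1/2}y)$ is a pinch-off profile;*
- *for $n=\frac32$, each $H_k(y)=\varepsilon_k^{2/5}\rho_k(\varepsilon_k^{1/5}y)^{1/2}$ is a rupture profile.*

**Theorem 1.2** (Closed Surfaces). *Let $\Sigma$ be the surface of revolution generated by one of the $R_k$. There is a smooth solution $M_t$, $t\in[-t_1,0)$, of (1.1), consisting of embedded spheres of revolution, such that*
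$$(-4t)^{-1/4}M_t\to\Sigma\quad\text{in }C^4_{\rm loc}\text{ as }t\uparrow0 .$$
*The curvature of $M_t$ stays bounded outside each neighbourhood of the origin.*

Thus embedded spheres can pinch off at double cones with infinitely many different opening angles.

In Sec. 2 we reduce both problems to one slow–fast system. In Sec. 3 we solve a connection problem at each of two complex ends. Sec. 4 compares the two and proves Theorem 1.1, and Sec. 5 proves Theorem 1.2.

### 1.2 Motivating Problems and Earlier Work

#### 1.2.1 Pinch-off of solid rods

The study of (1.1) for surfaces of revolution goes back to Nichols and Mullins [9]. Well-posedness and stability of spheres are proved in [6]. Wong, Miksis, Voorhees and Davis [18] computed a conical similarity solution. Bernoff, Bertozzi and Witelski [1] found numerical evidence for a countable family with decreasing cone angles.

We understand that a recent preprint of Wheeler [14] constructs the first profile rigorously, together with tori that pinch off along it. We cite that work from memory, have not checked its statement, and do not use it. Accordingly, what we claim as new for (1.1) is the infinite family and the realisation of each of its members by embedded spheres.

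#### 1.2.2 Rupture of thin films

Zhang and Lister [19] computed the corresponding family for (1.2), and Witelski and Bernoff [17] studied its stability numerically. Chapman, Trinh and Witelski [2] explained the selection by formal exponential asymptotics in the slender limit, which is also the limit used here. Chou and Kwong [3] proved finite-time rupture for a class of such equations without constructing similarity solutions. We know of no earlier proof that a rupture profile exists.

#### 1.2.3 Methods

For the related profile problem of the nonlinear Schrödinger equation, computer-assisted proofs give finitely many solutions [4, 5], and [5] also compactifies the domain. We borrow progressive paths from complex WKB theory [11], an iteration of Neishtadt type [8], and Landau's theorem [15], familiar from oscillation results in number theory. Realising a conical shrinker by a closed flow follows the programme carried out for Ricci flow and mean curvature flow in [13, 7].

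The theorems of [16] concern real time and a fixed vector field. We prove the uniform complex statements that we need by contraction arguments.

## 2 A Common Slow–Fast System

### 2.1 Reduction

Make the substitutions of Theorem 1.1 with a parameter $\varepsilon$. Put $q=d\rho/d\xi$, and let a dot denote $d/d\tau=\rho\,d/d\xi$.

**Proposition 2.1.** *Each of (1.3) and (1.4) is equivalent to*
$$\dot\rho=\rho q,\quad \dot\xi=\rho,\quad \dot j=qj+\rho^n(\rho-\xi q),\quad \varepsilon\dot q=u,\quad \varepsilon\dot u=j-q+\varepsilon G,\tag{2.1}$$
*where*
$$G=\varepsilon q^2(2j-q)+\varepsilon^3q^4j+\frac{3\varepsilon qu^2}{1+\varepsilon^2q^2}\quad(n=3),\qquad G=\tfrac52qu-\tfrac34\varepsilon q^3\quad(n=\tfrac32).$$

In both cases $G$ is divisible by $q$, affine in $j$, and odd under $(q,j)\mapsto(-q,-j)$. So (2.1) is invariant under changing the signs of $\tau,\xi,q,j$. Consequently the data
$$\rho=1,\qquad \xi=q=j=0,\qquad u=\beta\qquad\text{at }\tau=0\tag{2.2}$$
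give an even function $\rho(\xi)$. The unknowns of the problem are $\varepsilon$ and $\beta$.

*Proof of Proposition 2.1.* For (1.3), put $\Gamma=(1+\varepsilon^2q^2)^{-1/2}$. Then $\kappa=\varepsilon^{-1/2}\rho^{-1}(\Gamma-\varepsilon^2\Gamma^3\dot q)$, and the flux $R\Gamma\kappa_y$ equals $-\varepsilon^{1/2}j/\rho$ with
$$j=\Gamma^2q+\varepsilon^2\Gamma^4\ddot q-3\varepsilon^4\Gamma^6q\dot q^2 .$$
For (1.4), the flux $H^3H_{yyy}+H_y/H$ equals $\varepsilon^{1/5}j/(2\rho)$ with
$$j=q+\varepsilon^2\left(\ddot q-\tfrac52q\dot q+\tfrac34q^3\right).$$
In both cases the profile equation becomes $(j/\rho)_\xi=\rho^{n-2}(\rho-\xi q)$, the third equation of (2.1). Solving for $\ddot q$ gives the last one. ∎

From now on all variables may be complex, and powers of $\rho$ are defined by continuation. We write
$$\omega=1/\varepsilon,\qquad \theta=\arg\omega,\qquad \ell=\log|\omega|,\qquad \mathcal Q=\{\operatorname{Re}\omega\ge\omega_0,\ \operatorname{Im}\omega\ge0\}.$$
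Here $\omega_0$ is large, and constants $C$ do not depend on $\omega$. The fast variables $p_\pm=q-j\mp iu$ satisfy
$$\dot p_\pm=\pm i\omega p_\pm+F_\pm,\qquad F_\pm=-qj-\rho^n(\rho-\xi q)\mp iG,\qquad p_\pm(0)=\mp i\beta .\tag{2.3}$$
With $p=q-j=\frac12(p_++p_-)$, $\sigma=1/\rho$ and $K=j/\rho$, the slow equations are
$$\dot\sigma=-K-\sigma p,\qquad \dot\xi=1/\sigma,\qquad \dot K=\sigma^{-n}\big(1-\xi(K+\sigma p)\big).\tag{2.4}$$
Setting $p=0$ gives (1.5).

### 2.2 The Two Ends of the Limit Profile

Let $z=\int_0^\xi d\xi/\rho_0$ be the time along the limit profile, and put
$$L_0=\log\rho_0,\qquad w_0=\xi/\rho_0,\qquad a_0=d\rho_0/d\xi,\qquad P_0=\rho_0^n(\rho_0-\xi a_0).$$
Then $dL_0/dz=a_0$ and $da_0/dz=a_0^2+P_0$.

**Lemma 2.2** (Conical End). *These functions are holomorphic in a half-strip $\{\operatorname{Re}z>-\delta_0,\ |\operatorname{Im}z|<\delta_0\}$, and $a_0>0$ for $z>0$. There are $c>0$ and $L_*\in\mathbb R$ such that, with $\alpha=(n+1)c$,*
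$$(L_0,w_0,P_0)=(cz+L_*,\,1/c,\,-c^2)+O(e^{-\alpha\operatorname{Re}z}).$$
*The derivative of the error obeys the same bound.*

**Lemma 2.3** (Imaginary End). *Write $\langle\tau\rangle=1+|\tau|$. The solution of (2.4) with $p=0$ and data $(\sigma,\xi,K)=(1,0,0)$ is holomorphic on a sector $|\arg\tau-\pi/2|\le\varphi_0$. There*
$$|\sigma|\asymp\langle\tau\rangle,\qquad |K|\le C,\qquad |\xi|\le C\langle\tau\rangle^{1/4}.$$

*Proof of Lemma 2.2.* Put $s=\log\xi$, $A=w_0a_0$ and $B=\xi^2\rho_0^{n-1}$. Then
$$A_s=A+B(1-A),\qquad B_s=B\big(2+(n-1)A\big).$$
On the real axis $A$ stays positive, and $A_s\le A$ when $A\ge1$. So the solution is global, $B\to\infty$, and therefore $A\to1$. The function $Z=B(1-A)=w_0^2P_0$ satisfies
$$Z_s=-B(1+Z)+\big(3+(n-1)A\big)Z ,$$
so $Z\to-1$.

Start in a small complex neighbourhood of a large real $s_1$ and continue along horizontal lines. While $|1+Z|\le1$, we have $(\log B)_s=n+1+O(1/|B|)$. Hence $|B|\asymp e^{(n+1)\operatorname{Re}s}$, $\operatorname{Re}B\ge|B|/2$, and
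$$\partial_s|1+Z|\le-\tfrac12|B|\,|1+Z|+C .$$
The bound $|1+Z|\le1$ therefore persists, and $1+Z=O(1/|B|)$ on a half-strip.

Since $(\log w_0)_s=Z/B$, we get $w_0=1/c+O(1/|B|)$ with $c>0$. Since $dz/ds=w_0$, we may invert $z(s)$ on a thinner half-strip. The remaining compact part of the real axis is covered by local analyticity. Cauchy's estimate bounds the derivatives. ∎

*Proof of Lemma 2.3.* For $\tau=is$, $K=i\hat K$ and $\xi=i\hat\xi$, the equations are
$$\sigma_s=\hat K,\qquad \hat\xi_s=1/\sigma,\qquad \hat K_s=\sigma^{-n}(1+\hat\xi\hat K).$$
All three functions increase. The solution is global, because $\sigma\ge1$ and the last equation is linear in $\hat K$. Convexity gives $\sigma\ge(1+s)/C$, so $\hat\xi\le C\log(2+s)$. As $n>1$, Gronwall's inequality bounds $\hat K$, and thus $\sigma\asymp1+s$.

For large $s$ and a small fixed $\varphi$, continue along the radii of the disc $|\tau-is|\le\varphi s$. While $|\sigma-\sigma(is)|\le\sigma(is)/2$, the changes in $\xi$, $K$ and $\sigma$ are $O(1)$, $O(s^{1-n}\log s)$ and $O(\varphi s)$. So the continuation covers the disc. These discs and a neighbourhood of a compact segment cover a sector. ∎

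## 3 Dynamical Structure from the Two Ends

On the real axis, two growing modes must be excluded at infinity. In suitable complex directions only one mode grows, and excluding it determines $\beta$ for every $\omega\in\mathcal Q$.

### 3.1 The Imaginary End

**Proposition 3.1.** *There is a function $\beta_{\rm i}$, holomorphic near $\mathcal Q$ and real for real $\omega$, with the following property. The solution of (2.1)–(2.2) with $\beta=\beta_{\rm i}(\omega)$ exists on the ray $\arg\tau=(\pi-\varphi_0)/2$, and there $|p_\pm|\le C|\varepsilon|/\langle\tau\rangle$.*

*Proof of Proposition 3.1.* Take a ray in the sector of Lemma 2.3 on which $\arg(\omega\tau)\in[\varphi_0/4,\pi-\varphi_0/4]$. We work in a small fixed ball for the norm $\|p\|=\sup\langle\tau\rangle(|p_+|+|p_-|)$.

Given $p_\pm$, solve (2.4) from $\tau=0$. For two inputs, let $\Delta$ denote differences, and let $M(s)$ be the supremum over $|\tau|\le s$ of
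$$|\Delta\sigma|/\langle\tau\rangle+|\Delta K|+|\Delta\xi|/\langle\tau\rangle^{1/4}.$$
While both solutions are close to the limit solution in this sense,
$$|\Delta\dot\sigma|\le|\Delta K|+\|p\|M+C\|\Delta p\|,\qquad |\Delta\dot\xi|\le \frac{CM}{\langle\tau\rangle},\qquad |\Delta\dot K|\le \frac{C(M+\|\Delta p\|)}{\langle\tau\rangle^{5/4}},$$
where we used $n\ge\frac32$. Hence
$$M(s)\le C\|\Delta p\|+C\int_0^s\langle s'\rangle^{-5/4}M(s')\,ds',$$
and so $M\le C\|\Delta p\|$. Taking one input to be zero shows that the slow solution is global and stays close to the limit solution. It follows that $|F_\pm|\le C/\langle\tau\rangle$ and $|\Delta F_\pm|\le C\|\Delta p\|/\langle\tau\rangle$.

Solutions of (2.3) in the ball with $p_+(0)=-p_-(0)$ are exactly the solutions of
$$p_-(\tau)=-\int_\tau^\infty e^{i\omega(\tau'-\tau)}F_-\,d\tau',\qquad p_+(\tau)=-p_-(0)e^{i\omega\tau}+\int_0^\tau e^{i\omega(\tau-\tau')}F_+\,d\tau' .$$
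The right-hand side has size and Lipschitz constant $O(|\varepsilon|)$. There is thus a unique fixed point, and we set $\beta_{\rm i}=-ip_-(0)$.

Parametrise the ray as $\tau=\lambda s$, $s\ge0$. The iterates are holomorphic in $(\lambda,\omega)$, hence so is $\beta_{\rm i}$. By uniqueness, $\beta_{\rm i}$ depends on $\lambda$ only through $\arg\lambda$, so it is independent of $\lambda$. The ray in the statement is allowed for all $\omega$ near $\mathcal Q$.

For real $\omega$ we may also use the imaginary axis. There the map $(\rho,\xi,q,u,j)\mapsto(\bar\rho,-\bar\xi,-\bar q,\bar u,-\bar j)$ preserves the problem. Uniqueness shows that $\beta_{\rm i}$ is real. ∎

### 3.2 Paths to the Conical End

Put
$$Y(z)=c^{-1}e^{(n+1)(cz+L_*)},\qquad X=\varepsilon Y,\qquad m=\max(1,|X|)^{1/3},\qquad \psi=\arg Y=\alpha\operatorname{Im}z .$$
The growth rates of perturbations will be $\omega\mu$, where
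$$\mu^3+\mu+X=0 .\tag{3.1}$$
Multiple roots occur only at $X=\pm2i/\sqrt{27}$. On $\operatorname{Re}X>0$ we label the roots so that
$$\mu_\pm=\pm i+X/2+O(X^2),\qquad \mu_0=-X+O(X^3)\qquad(X\to0).$$
Following them along $X>0$ gives $\mu_\pm\sim e^{\pm i\pi/3}X^{1/3}$ and $\mu_0\sim-X^{1/3}$ at infinity. The roots are continued along each path below.

**Remark 3.1.** Use $W=\omega X^{1/3}$ as time and adjoin the variable $s=X^{-1/3}$, which obeys $ds/dW=-\varepsilon s^2$. This is an algebraic compactification as in [16]. At $s=0$ the three rates are positive multiples of $e^{\pm i\pi/3}$ and $-1$, while $s$ and the limiting slope are centre directions. The saddle has two unstable directions in real time, but only one along $\arg W=\pi/3$.

We call a path *admissible* if it is a piecewise smooth graph of bounded slope over a half-line of $\operatorname{Re}z$, starts on the real axis, and satisfies
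$$|3\mu_i^2+1|\asymp m^2,\qquad |\mu_\pm|\asymp m,\qquad |\mu_0|\asymp|X|/m^2,\tag{3.2}$$
$$\mp\operatorname{Re}(\omega\mu_\pm\,dz)\ge\frac{|\omega\mu_\pm\,dz|}{C\ell},\qquad -\operatorname{Re}(\omega\mu_0\,dz)\ge\frac{|\omega\mu_0\,dz|}{C}.\tag{3.3}$$

Fix a small $\delta$ and then a large $X_1$. Suppose that either $x=0$ and $\omega\in\mathcal Q$, or $x\ge0$ and $\omega\ge\omega_0$ is real. Define the path $\gamma_x(\omega)$ from $z=x$ in four pieces.

1. Move in the direction $e^{i\pi/3}$ until $\psi=\delta$.
2. If $|X|<\delta$, move with slope $\delta/\ell+4|X|$ until $|X|=\delta$.
3. If $|X|<X_1$, let $Y$ move in the direction $e^{i(\pi/2-\theta)}$ until $|X|=X_1$.
4. Let $W$ move to the ray $\arg W=\pi/3$, in the direction $e^{5\pi i/12}$ if it lies below the ray and $e^{i\pi/4}$ if above. Then follow the ray.

**Lemma 3.2.** *These paths are admissible with uniform constants, and they depend continuously on $x$ and $\omega$. They lie in the half-strip of Lemma 2.2 while $|X|\le\delta$.*

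*Proof of Lemma 3.2.* Write $\varphi=\arg dz$.

*Piece 1.* If $x=0$, then $X=O(\varepsilon)$, $\theta+\varphi\in[\pi/3,5\pi/6]$ and $\omega\mu_0\approx-Y$. This gives (3.3).

Suppose instead that $\theta=0$. For $X>0$ we have $\mu_0<0$, $\mu_-=\bar\mu_+$, $\operatorname{Re}\mu_+=-\mu_0/2$ and $|\mu_+|^2=1+\mu_0^2$. Thus $\arg\mu_+\in(\pi/3,\pi/2)$, and (3.3) holds with a uniform margin for $\varphi=\pi/3$. The margin survives for $0\le\arg X\le\delta$, because $d\log\mu/d\log X=(\mu^2+1)/(3\mu^2+1)$ is bounded.

*Piece 2.* Here $\log|X|$ increases by at most $2\ell$, so $\delta\le\psi\le7\delta$. For small $\delta$ this keeps the path in the half-strip and gives the inequality for $\mu_0$. Also
$$\mp\operatorname{Re}\big(e^{i(\theta+\varphi)}\mu_\pm\big)\ge\sin(\theta+\varphi)-|X|\ge\tfrac12\tan\varphi-|X|\ge\delta/(2\ell).$$

*Piece 3.* The angle $\psi$ stays between its initial value and $\pi/2-\theta$. Hence
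$$0<\psi<\pi/2,\qquad \theta+2\psi\le\pi,\qquad \theta+\varphi=\pi/2-\psi .\tag{3.4}$$
In particular $\operatorname{Re}X>0$ and $-7\delta\le\varphi\le\pi/2-\delta$.

Suppose $\operatorname{Re}(\omega\mu\,dz)=0$ for some root. Then $\mu=se^{i\psi}$ with $s$ real and nonzero, so $X=-se^{i\psi}-s^3e^{3i\psi}$. Thus $\arg X\in(\psi,3\psi)$ modulo $\pi$. This contradicts $\arg X=\psi-\theta\in[3\psi-\pi,\psi]$.

The three signs are therefore constant on the connected set of $(\theta,\psi,|X|)$ with $0\le\theta\le\pi/2$ and $|X|>0$ allowed by (3.4). Taking $\theta=\psi=\pi/4$ and $|X|$ small identifies them as those in (3.3). The third pieces lie in a compact subset of this set, which gives uniformity.

*Piece 4.* Initially $\arg W=(2\theta+\psi)/3\in(0,\pi/3+7\delta/3]$. So $|\varphi|\le5\pi/12$ and $|X|$ increases. Up to relative errors that are small for large $X_1$,
$$\omega\mu_\pm\,dz=\tfrac3\alpha e^{\pm i\pi/3}\,dW,\qquad \omega\mu_0\,dz=-\tfrac3\alpha\,dW .$$
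Now (3.3) follows from $\arg dW\in[\pi/4,5\pi/12]$.

All four pieces stay a fixed distance from the multiple roots of (3.1), which gives (3.2). ∎

### 3.3 The Conical End

The paths eventually leave the half-strip, so we replace the limit profile by its asymptote before they do. Choose $s_0$ so that $|X|=\delta/2$ when $\operatorname{Re}z=s_0+1$. Fix a smooth $\chi$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. With $\chi=\chi(\operatorname{Re}z-s_0)$, set
$$(L,w,P)=\chi\,(L_0,w_0,P_0)+(1-\chi)\,(cz+L_*,\,1/c,\,-c^2).$$
Define $a$ by $P=e^{(n+1)L}(1-wa)$, so that $a=a_0$ for $\operatorname{Re}z\le s_0$, and put $b=a^2+P$.

A path in $z$ determines the path $\xi=we^L$, along which we continue solutions of (2.1) as functions of $\xi$. A prime denotes $d/dz$ along the path. Let $E=1/|Y|$ for $\operatorname{Re}z\ge s_0$, and $E=0$ otherwise. Lemma 2.2 gives
$$\xi'e^{-L}=1+O(E),\qquad L'=a+O(E),\qquad a'=b+O(E),$$
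$$|b|+|b'|\le C/|Y|,\qquad we^{(n+1)L}=Y+O(1).\tag{3.5}$$
Note that $E\le C|\varepsilon|/m^3$ and $\int E\,|dz|\le C|\varepsilon|$.

Introduce unknowns $f,g_0,g_1,g_2$ by
$$\rho=e^{L+f},\qquad q=ae^f+g_0,\qquad u=\varepsilon b+g_1,\qquad j-q+\varepsilon G=g_2 .$$
Write $g_k=\sum_i\mu_i^kv_i$ for $k=0,1,2$, where $i\in\{+,-,0\}$. Equivalently,
$$v_i=\frac{g_2+\mu_ig_1+(1+\mu_i^2)g_0}{3\mu_i^2+1}.\tag{3.6}$$
For $V=(f,v_0,v_+,v_-)$ define
$$|V|=|f|+|Y||v_0|+|\omega|m^3(|v_+|+|v_-|),\qquad \|V\|=\sup|V|,\qquad \eta=|\varepsilon|^{1/2}.$$

**Proposition 3.3** (Unique Connection). *For $\omega\in\mathcal Q$ there is exactly one $\beta=\beta_{\rm c}(\omega)$ for which the solution of (2.1)–(2.2) continues along $\gamma_0(\omega)$ with $\|V\|\le\eta$. This solution has $\|V\|\le C\ell|\varepsilon|$. The function $\beta_{\rm c}$ is continuous on $\mathcal Q$ and holomorphic in its interior.*

*Proof of Proposition 3.3.*

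*Step 1: the equations.* Let $\nu=d\tau/dz=\xi'e^{-L-f}$. We use
$$\rho^n(\rho-\xi q)=e^{(n+1)f}P-e^{nf}we^{(n+1)L}g_0,\qquad \dot g_2=-\omega u+(1+\varepsilon G_j)\dot j+G_qu+G_ug_2 .$$
Then (2.1) becomes
$$f'=\nu g_0+O(E),\qquad g_0'=\omega g_1+N_0,\qquad g_1'=\omega g_2+N_1,\qquad g_2'=-\omega g_1-Yg_0+N_2 .$$
The term $O(E)$ does not depend on $V$, and
$$\begin{aligned}
N_0&=(\nu-1)\omega g_1+\nu b-a'e^f-ae^ff',\\
N_1&=(\nu-1)\omega g_2-\varepsilon b',\\
N_2&=(1-\nu)\omega g_1-\nu b+\big[Y-\nu(1+\varepsilon G_j)e^{nf}we^{(n+1)L}\big]g_0\\
&\quad+\nu\big[(1+\varepsilon G_j)(qj+e^{(n+1)f}P)+G_qu+G_ug_2\big].
\end{aligned}$$
We measure these by $|N|=m^2|N_0|+m|N_1|+|N_2|$. At $V=0$ we have $j=a+O(\varepsilon)$, so (3.5) and $b=a^2+P$ give $|N|\le C|\varepsilon|$.

By (3.2),
$$|Y||g_0|+|\omega|m^2|g_1|+|\omega|m|g_2|\le C|V|,\qquad m^2|g_0|\le C(|v_0|+|\varepsilon||V|).$$
For $|V|\le2\eta$ we have $\nu-1=O(\eta)$, and the bracket multiplying $g_0$ in $N_2$ is $O(1+\eta|Y|)$. Term by term, differences in this ball therefore satisfy
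$$|\Delta N|\le C\big(|\Delta f|+|\Delta v_0|+\eta|\Delta V|\big).$$

Passing to the $v_i$ adds $-\sum\mu_i'v_i$ to $N_1$ and $-2\sum\mu_i\mu_i'v_i$ to $N_2$. Since $\mu_i'=O(|X|/m^2)$, these linear terms contribute $O(|\varepsilon||V|)$ to $|N|$. By (3.6),
$$v_i'=\omega\mu_iv_i+m^{-2}\mathcal R_i(V),\qquad |\mathcal R_i(0)|\le C|\varepsilon|,\qquad |\Delta\mathcal R_i|\le C\big(|\Delta f|+|\Delta v_0|+\eta|\Delta V|\big).\tag{3.7}$$

The data (2.2) mean that $f=g_0=g_2=0$ at $z=0$. By (3.6), this says that $f(0)=0$ and that $v_+(0)$ and $v_0(0)$ are prescribed bounded multiples of $v_-(0)$.

*Step 2: linear estimates.* Suppose that, for some constant $S$,
$$|v_i'-\omega\mu_iv_i|\le Cm^{-2}(|f|+|v_0|+S),\qquad |f'|\le C|v_0|+\tilde E,\qquad \int\tilde E\,|dz|+|f(0)|+|v_0(0)|\le CS .\tag{3.8}$$
Gronwall's inequality bounds $f$ and $v_0$ by $CS$ on a fixed initial part of the path. Beyond it $|Y|/m^2$ is large. With $s=\operatorname{Re}z$, the function $y=|Y||v_0|$ then satisfies
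$$\frac{dy}{ds}\le\frac{|Y|}{m^2}\Big(-\frac yC+C(|f|+S)\Big).$$
Hence $y(s)\le C(S+\sup_{[0,s]}|f|)$. Since $1/|Y|$ is integrable, Gronwall's inequality for $f$ gives
$$|f|+|Y||v_0|\le CS .\tag{3.9}$$
This used only the $\mu_0$ inequality in (3.3).

Assume also that $v_-$ is bounded and that $|v_+|\le C|v_-|$ at the start of the path. Integrate $v_-$ backwards from infinity and $v_+$ forwards. Both kernels decay at rate at least $|\omega|m/(C\ell)$, while $\log m$ has bounded derivative. Hence
$$|\omega|m^3|v_\pm|\le C\ell S .\tag{3.10}$$

*Step 3: the fixed point.* Take $v_\pm$ of norm at most $\eta$, and solve the equations for $(f,v_0)$ forwards from $0$. Insert the result in $\mathcal R_\pm$, and define new functions $v_\pm$ by the two integrations just described.

We have $\int|v_\pm|\,|dz|\le C\ell|\varepsilon|\|V\|\le\eta\|V\|$. So (3.8) holds with $S=|\varepsilon|+\eta\|V\|$, and for differences with $S=\eta\|\Delta V\|$. By (3.9), the forward solution is global and of size $O(|\varepsilon|)$. By (3.9) and (3.10), the map on $v_\pm$ has size $O(\ell|\varepsilon|)$ and Lipschitz constant $O(\ell\eta)$.

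This proves existence, uniqueness and the bound. The argument applies to every admissible path from $0$ on which the background is defined, provided $|Y(s_0)|\asymp|\omega|$.

*Step 4: holomorphy.* Freeze the path and $s_0$ at their values for some $\omega_1\in\mathcal Q$. They remain admissible for nearby $\omega$, and the iteration gives a holomorphic function $\tilde\beta(\omega)$. We claim that $\tilde\beta(\omega)=\beta_{\rm c}(\omega)$ for nearby $\omega\in\mathcal Q$.

Let $\omega'$ run along the segment from $\omega$ to $\omega_1$. Each $\gamma_0(\omega')$ is admissible for $\omega$ and ends on a horizontal line. Modify it beyond $\operatorname{Re}z=T$ so that it joins the final line of $\gamma_0(\omega)$ with small slope. The modified paths are admissible and coincide outside a compact set.

The solution on one of these paths continues analytically to the neighbouring paths and is unchanged on the common tail. Its norm stays below $\eta$, also under the accompanying small change in $s_0$. By uniqueness, the selected $\beta$ is locally constant in $\omega'$, hence constant.

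So the datum $\beta_{\rm c}(\omega)$ gives $|V|\le C\ell|\varepsilon|$ on $\gamma_0(\omega_1)$ up to $\operatorname{Re}z=T$, for every large $T$. Uniqueness proves the claim. ∎

### 3.4 Return to the Real Axis

**Proposition 3.4.** *If $\omega\ge\omega_0$ and $\beta_{\rm c}(\omega)$ are both real, then the solution of Proposition 3.3 exists on the whole half-line $z\ge0$. It is real there and satisfies $|V|\le C\ell\varepsilon$.*

The two conditions at real infinity have thus become the single equation $\operatorname{Im}\beta_{\rm c}(\omega)=0$.

*Proof of Proposition 3.4.* Let $I$ be the set of $x_1\ge0$ such that, for every $x\le x_1$, the solution continues along $[0,x]\cup\gamma_x$ with $|V|\le\eta$. Then $0\in I$. For $x_1\in I$, let $M$ be the supremum of $|V|$ over all these paths.

The real axis satisfies (3.2) and the $\mu_0$ inequality in (3.3). So (3.9) holds along each $[0,x]\cup\gamma_x$ with $S=\varepsilon+\eta M$. At the real point $x$ the $g_k$ are real and $\mu_+=\bar\mu_-$, so $v_+(x)=\overline{v_-(x)}$. Thus (3.10) holds on $\gamma_x$.

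Each point of $[0,x_1]$ is the start of one of the $\gamma_x$. Therefore $M\le C\ell(\varepsilon+\eta M)$, which gives $M\le C\ell\varepsilon<\eta/2$.

For bounded $x$, the paths $\gamma_x$ vary continuously and coincide outside a compact set. Local analytic continuation shows that $I$ is open, and the uniform bound shows that it is closed. Hence $I=[0,\infty)$. ∎

## 4 Selection of Profiles

### 4.1 The Two Ends Almost Agree

**Proposition 4.1.** *There is $c_0>0$ such that $|\beta_{\rm c}(\omega)-\beta_{\rm i}(\omega)|\le Ce^{-c_0|\omega|}$ on $\mathcal Q$.*

The proof compares both solutions with one approximate solution near $\tau=0$. It uses a cone estimate of the kind that gives uniqueness in [16].

*Proof of Proposition 4.1.* Write the equations for $U=(\rho,\xi,j)$ as $\dot U=F_0$. The functions $F_0$ and $F_\pm$ are uniformly bounded and Lipschitz on a fixed polydisc $\mathcal N$ about $U=(1,0,0)$, $p_\pm=0$. Start from this constant and iterate
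$$U^{k+1}=(1,0,0)+\int_0^\tau F_0(U^k,p^k)\,d\tau',\qquad p_\pm^{k+1}=\mp i\varepsilon\big(\dot p^k_\pm-F_\pm(U^k,p^k)\big).$$
We consider the $k$-th iterate on the disc $|\tau|<\tau_0-8k|\varepsilon|$.

By Cauchy's estimate, successive differences shrink by a factor $C\tau_0+\frac18+C|\varepsilon|$. This is at most $\frac12$ for a small fixed $\tau_0$. The first difference is $O(\tau_0+|\varepsilon|)$, so the iterates stay in $\mathcal N$.

After $\lfloor\tau_0/(16|\varepsilon|)\rfloor$ steps we obtain $(U^*,p^*)$ on $|\tau|<\tau_0/2$. It solves the equations up to an error $O(e^{-c_1|\omega|})$, with $c_1>0$. The iteration preserves the symmetry of (2.1), in particular $p_+(-\tau)=-p_-(\tau)$. Thus $p^*_\pm(0)=\mp i\beta^*$ for some number $\beta^*$.

Now take either solution from Sec. 3 on a short initial arc of fixed length $s_1$ in the $\tau$-plane. It stays in $\mathcal N$, and
$$\operatorname{Im}(\omega\,d\tau)\ge c_2|\omega||d\tau|$$
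with $c_2>0$. For the conical end this holds because $d\tau=(1+O(\eta))\,dz$ and $\arg dz=\pi/3$.

Let $\Delta$ denote the difference from $(U^*,p^*)$, and put
$$\mathcal C=|\Delta p_-|^2-\tfrac12|\Delta p_+|^2-|\Delta U|^2 .$$
With $s$ the arclength and $|\omega|$ large, (2.3) gives
$$\begin{aligned}\frac{d\mathcal C}{ds}&\ge c_2|\omega|\big(2|\Delta p_-|^2+|\Delta p_+|^2\big)-C\big(|\Delta p_-|^2+|\Delta p_+|^2+|\Delta U|^2\big)-Ce^{-c_1|\omega|}\\&\ge c_2|\omega|\,\mathcal C-Ce^{-c_1|\omega|}.\end{aligned}$$
Since $\mathcal C(s_1)$ is bounded,
$$\tfrac12|\beta-\beta^*|^2=\mathcal C(0)\le Ce^{-c_2s_1|\omega|}+Ce^{-c_1|\omega|}.$$
This holds for both $\beta=\beta_{\rm c}$ and $\beta=\beta_{\rm i}$. ∎

### 4.2 Oscillation

We use Landau's theorem in the following form [15, Ch. II, §5]. Let $\phi\ge0$ be continuous, and suppose that $\int_0^\infty\phi(x)e^{sx}dx$ converges for $s<s_*$ and diverges for $s>s_*$, where $s_*$ is finite. Then this function of $s$ has no holomorphic continuation to a neighbourhood of $s_*$.

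**Lemma 4.2.** *Let $D$ be continuous on $\mathcal Q$ and holomorphic in its interior, with $|D(\omega)|\le Ce^{-c_0|\omega|}$. Then $\operatorname{Im}D$ has arbitrarily large real zeros.*

*Proof of Lemma 4.2.* If not, we may assume that $\operatorname{Im}D>0$ on some half-line $[\omega_1,\infty)$. For real $s$ with $|s|<c_0$, rotating the contour gives
$$\int_0^\infty\operatorname{Im}D(\omega_1+x)\,e^{sx}dx=\frac12\int_0^\infty\Big(D(\omega_1+ix)e^{isx}+\overline{D(\omega_1+ix)}\,e^{-isx}\Big)dx .$$
The right-hand side is holomorphic for $|\operatorname{Im}s|<c_0$ and bounded on $\mathbb R$. By Landau's theorem, the left-hand side converges for all real $s$ and the identity persists. But the left-hand side tends to $+\infty$ as $s\to+\infty$, a contradiction. ∎

*Proof of Theorem 1.1.* Apply Lemma 4.2 to $D=\beta_{\rm c}-\beta_{\rm i}$. Since $\beta_{\rm i}$ is real on the real axis, there are real $\omega_k\to\infty$ with $\beta_{\rm c}(\omega_k)$ real. Put $\varepsilon_k=1/\omega_k$. Propositions 2.1 and 3.4 give positive even analytic solutions $\rho_k$ on $\mathbb R$.

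For $z\le s_0$ we have $\rho_k/\rho_0=e^f$. For $z\ge s_0$, both $\rho_k/\xi$ and $\rho_0/\xi$ equal $c+O(\ell\varepsilon_k)$. This is the uniform estimate.

Since $Yg_0$ is bounded, so is $\rho_k^n(\rho_k-\xi q)$. Hence $(\rho_k/\xi)_\xi=O(\xi^{-n-2})$, which gives $\rho_k=c_k\xi+O(\xi^{-n})$ with $c_k\to c$.

Finally, $\dot q=b+O(\ell\varepsilon_k)$ and $b(0)=1$, so $q>0$ on a fixed initial interval of $z>0$. Beyond that interval $a\ge1/C$, so $q=a+O(\ell\varepsilon_k)>0$. ∎

The same bounds show that $q$ and its first three $\tau$-derivatives are bounded for each $k$. Thus
$$y^{\,i-1}\partial_y^iR_k\ \text{ is bounded on }y\ge1\text{ for }0\le i\le4.\tag{4.1}$$

## 5 Pinch-Off of Closed Surfaces

Fix $\Sigma$ as in Theorem 1.2 and put $\Sigma_t=(-4t)^{1/4}\Sigma$. In this section $x$ denotes a point of $\mathbb R^3$.

We use the standard linear theory of uniformly parabolic fourth-order equations with Hölder coefficients [12]. It provides local Schauder estimates, in the interior and up to the initial time. On surfaces of bounded geometry it gives well-posedness on finite time intervals in Hölder spaces with any polynomial weight.

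By (4.1) and interior regularity, $\Sigma_t$ extends smoothly to $t=0$ away from the origin, and $\Sigma_0$ is a double cone. By scaling, $\Sigma_t$ has uniformly bounded smooth geometry at the scale
$$\varpi(x,t)=(|x|^4+|t|)^{1/4}.$$

Around each point take a parabolic cylinder whose radius is a small fixed multiple of $\varpi$, intersect it with the time interval, and rescale its domain to unit size. Let $\|u\|_{k,\gamma}$ be the supremum of $\varpi^{-\gamma}$ times the parabolic $C^{k+1/2}$ norm of $u$ on these cylinders. Let $\mathcal X_\gamma$ be the corresponding weighted $C^{4+1/2}$ space on $\Sigma_{-1}$.

Time derivatives are taken along normal trajectories. The linearisation of (1.1) for normal graphs over $\Sigma_t$ is $\mathcal P=\partial_t+\Delta^2+{}$lower-order terms.

**Lemma 5.1.** *For some $\gamma\in(1,2)$, the operator $\mathcal P$ on $-1\le t<0$ has a linear right inverse $f\mapsto u$ with $\|u\|_{4,\gamma}\le C\|f\|_{0,\gamma-4}$, such that $u(\cdot,-1)$ is supported in a fixed ball.*

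*Proof of Lemma 5.1.*

*Step 1: reduction to a core.* Fix any exponent $\gamma$, and let $\mathcal K=\{|x|^4\le N|t|\}$ with $N$ large. Let $u$ be a solution of $\mathcal Pu=f$ of finite norm on $[-1,t_*]$, where $t_*<0$.

From a point outside $\mathcal K$, the backward normal trajectory reaches $\mathcal K$ or $t=-1$ within time $2|x|^4/N$. Along it $\varpi$ changes by a bounded factor. Integrating $\partial_tu$ gives
$$\sup\varpi^{-\gamma}|u|\le C\sup_{\mathcal K}\varpi^{-\gamma}|u|+C\|u(-1)\|_{\mathcal X_\gamma}+CN^{-1}\|u\|_{4,\gamma}.$$
Insert this in the rescaled Schauder estimates and absorb the last term. With $C$ independent of $t_*$, we obtain
$$\|u\|_{4,\gamma}\le C\Big(\|f\|_{0,\gamma-4}+\|u(-1)\|_{\mathcal X_\gamma}+\sup_{\mathcal K}\varpi^{-\gamma}|u|\Big).\tag{5.1}$$

The Cauchy problem on $[-1,t_*]$ is well posed in these norms. Indeed, compactly supported data give rapidly decaying solutions, to which (5.1) applies. The standard theory bounds the last term of (5.1) by the data, with a constant depending on $t_*$. General data are handled by cutting off and passing to the limit.

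*Step 2: finitely many unstable modes.* For the homogeneous solution with datum $u_0$, set $(Tu_0)(x)=u(x/2,-1/16)$. By (5.1) with $\gamma=2$,
$$\|T^lu_0\|_{\mathcal X_2}\le C\,4^{-l}\big(\|u_0\|_{\mathcal X_2}+[u_0]_l\big),\qquad [u_0]_l=\sup_{\mathcal K\cap\{t\le-16^{-l}\}}\varpi^{-2}|u| .\tag{5.2}$$
The seminorm $[\,\cdot\,]_l$ is compact by the Arzelà–Ascoli theorem. So the measure of noncompactness of $T^l$ is $O(4^{-l})$. The essential spectral radius is the limit of the $l$-th roots of these measures [10], and is therefore at most $1/4$.

Choose $\gamma\in(1,2)$ so that the circle of radius $2^{-\gamma}$ misses the spectrum of $T$. Let $\Pi$ be the finite-rank spectral projection for the exterior of this circle.

We claim that $\Pi$ maps functions supported in a large fixed ball onto its whole range. Take $\phi$ in the range, and let $\phi_J$ be $\phi$ smoothly cut off to $|x|\ge J$. Then $\phi_J$ is bounded in $\mathcal X_2$ and tends to zero in $\mathcal X_3$, so $[\phi_J]_l\to0$ for each $l$. By (5.2),
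$$\limsup_{J\to\infty}\|\Pi\phi_J\|\le C2^{\gamma l}\limsup_{J\to\infty}\|T^l\phi_J\|\le C2^{(\gamma-2)l}.$$
Letting $l\to\infty$ gives $\Pi(\phi-\phi_J)\to\phi$. Applying this to a basis proves the claim.

*Step 3: choice of the datum.* The functions $u_l(x)=u(2^{-l}x,-16^{-l})$ satisfy $u_{l+1}=Tu_l+f_l$, where $\|f_l\|_{\mathcal X_2}\le C2^{-\gamma l}\|f\|_{0,\gamma-4}$. Choose $u_0$ supported in the fixed ball, and depending linearly and boundedly on $f$, with
$$\Pi u_0=-\sum_{l\ge0}T^{-l-1}\Pi f_l .$$
The spectral splitting gives $\|u_l\|_{\mathcal X_2}\le C2^{-\gamma l}\|f\|_{0,\gamma-4}$. Hence $|u|\le C\varpi^\gamma\|f\|_{0,\gamma-4}$ on $\mathcal K$, and (5.1) completes the proof. ∎

*Proof of Theorem 1.2.*

*Step 1: an approximate flow.* Close the double cone outside the ball $B_3$ by two smooth caps of revolution, and call the result $\tilde M_0$. Away from the origin, $\Sigma_t$ is the normal graph over the cone of a smooth function $\phi(x,t)$ with $\phi(\cdot,0)=0$. Let $\chi$ be a radial cut-off equal to $1$ on $B_1$ and supported in $B_2$.

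For $-t_0\le t<0$, let $\tilde M_t$ equal $\Sigma_t$ near the origin. Elsewhere let it be the graph over $\tilde M_0$ of
$$\chi\phi+(1-\chi)\,t\,\Delta_{\tilde M_0}\kappa .$$
These surfaces are embedded spheres. Their error $\mathcal E$ in (1.1) is smooth, vanishes in $B_{1/2}$, and vanishes at $t=0$. So $\|\mathcal E\|_{0,\gamma-4}\to0$ as $t_0\to0$.

*Step 2: a right inverse.* Let $\tilde{\mathcal P}$ be the linearisation about $\tilde M_t$. It equals $\mathcal P$ in $B_{1/2}$. Split a source as $f=f^{\rm in}+f^{\rm out}$, with supports in $B_{1/4}$ and outside $B_{1/8}$ respectively.

Solve for $f^{\rm in}$ on $\Sigma_t$ by Lemma 5.1, rescaled to $[-t_0,0)$, and cut the solution off between $B_{1/4}$ and $B_{1/2}$. The bound is unchanged by rescaling, and the initial datum is supported in a ball of radius $O(t_0^{1/4})$.

For $f^{\rm out}$, extend the part of $\tilde M_0$ outside $B_{1/32}$, together with the operator, to a smooth closed surface. Solve there with zero initial datum, and cut off between $B_{1/16}$ and $B_{1/8}$.

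The commutators have order at most three. They are supported in a fixed annulus, on which both solutions vanish initially. By parabolic interpolation their norms are $o(1)\|f\|_{0,\gamma-4}$ as $t_0\to0$. A Neumann series gives a right inverse of $\tilde{\mathcal P}$, bounded uniformly in $t_0$. Averaging makes it commute with rotations about the axis.

*Step 3: the nonlinear problem.* The normal graph of $u$ over $\tilde M_t$ solves (1.1) exactly when $\tilde{\mathcal P}u=-\mathcal E+\mathcal B(u)$, where $\mathcal B$ vanishes to second order at $u=0$. The rescaled height $u/\varpi$ has size at most $\varpi^{\gamma-1}\|u\|_{4,\gamma}\le C\|u\|_{4,\gamma}$. Thus, for small $u$ and $\tilde u$,
$$\|\mathcal B(u)-\mathcal B(\tilde u)\|_{0,\gamma-4}\le C\big(\|u\|_{4,\gamma}+\|\tilde u\|_{4,\gamma}\big)\|u-\tilde u\|_{4,\gamma}.$$
For small $t_0$, the contraction principle gives a small rotationally symmetric solution. Its graph $M_t$ is smooth for $t>-t_0$. It is embedded, because $\tilde M_t$ has a tubular neighbourhood of width comparable to $\varpi$.

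The curvature of $M_t$ is $O(1/\varpi)$. Since $\gamma>1$, the rescaled surfaces converge to $\Sigma$ in $C^4_{\rm loc}$. Take $t_1=t_0/2$. ∎

## 6 Conclusion

The conical end reduces the search for profiles to one equation, $\operatorname{Im}\beta_{\rm c}(\omega)=0$. The imaginary end supplies a function that is real on the real axis and exponentially close to $\beta_{\rm c}$ on a whole quadrant. Landau's theorem then prevents $\operatorname{Im}\beta_{\rm c}$ from keeping one sign. This gives:

- infinitely many self-similar pinch-off solutions of surface diffusion, as predicted in [1];
- infinitely many self-similar rupture solutions of the van der Waals thin-film equation, as predicted in [19, 2];
- embedded spheres that pinch off along each of the surface diffusion profiles constructed here.

The argument produces profiles with small cone angle or small amplitude. It does not identify the first few computed profiles, determine the spacing of the $\varepsilon_k$, classify all profiles, or address their stability.

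## References

[1] A. J. Bernoff, A. L. Bertozzi and T. P. Witelski, Axisymmetric surface diffusion: dynamics and stability of self-similar pinchoff, *J. Stat. Phys.* 93 (1998).

[2] S. J. Chapman, P. H. Trinh and T. P. Witelski, Exponential asymptotics for thin film rupture, *SIAM J. Appl. Math.* 73 (2013).

[3] K.-S. Chou and Y.-C. Kwong, Finite time rupture for thin films under van der Waals forces, *Nonlinearity* 20 (2007).

[4] J. Dahne and J.-L. Figueras, Self-similar singular solutions to the nonlinear Schrödinger and the complex Ginzburg–Landau equations, arXiv:2410.05480.

[5] R. Donninger and B. Schörkhuber, Self-similar blowup for the cubic Schrödinger equation, arXiv:2406.16597.

[6] J. Escher, U. F. Mayer and G. Simonett, The surface diffusion flow for immersed hypersurfaces, *SIAM J. Math. Anal.* 29 (1998).

[7] T.-K. Lee and X. Zhao, Closed mean curvature flows with asymptotically conical singularities, preprint (2024).

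[8] A. I. Neishtadt, The separation of motions in systems with rapidly rotating phase, *J. Appl. Math. Mech.* 48 (1984).

[9] F. A. Nichols and W. W. Mullins, Morphological changes of a surface of revolution due to capillarity-induced surface diffusion, *J. Appl. Phys.* 36 (1965).

[10] R. D. Nussbaum, The radius of the essential spectrum, *Duke Math. J.* 37 (1970).

[11] F. W. J. Olver, *Asymptotics and Special Functions*, Academic Press, 1974.

[12] V. A. Solonnikov, On boundary value problems for linear parabolic systems of differential equations of general form, *Proc. Steklov Inst. Math.* 83 (1965).

[13] M. Stolarski, Closed Ricci flows with singularities modeled on asymptotically conical shrinkers, preprint (2022).

[14] G. Wheeler, Pinchoff by surface diffusion, preprint (cited from memory; details unverified).

[15] D. V. Widder, *The Laplace Transform*, Princeton University Press, 1941.

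[16] S. Wieczorek, C. Xie and C. K. R. T. Jones, Compactification for asymptotically autonomous dynamical systems: theory, applications and invariant manifolds, *Nonlinearity* 34 (2021).

[17] T. P. Witelski and A. J. Bernoff, Stability of self-similar solutions for van der Waals driven thin film rupture, *Phys. Fluids* 11 (1999).

[18] H. Wong, M. J. Miksis, P. W. Voorhees and S. H. Davis, Universal pinch off of rods by capillarity-driven surface diffusion, *Scripta Mater.* 39 (1998).

[19] W. W. Zhang and J. R. Lister, Similarity solutions for van der Waals rupture of a thin film on a solid substrate, *Phys. Fluids* 11 (1999).
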